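\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{corollary}[theorem]{\sc Corollary}
\newtheorem{definition}[theorem]{\sc Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\qedsymbol}{{\it Q.E.D.}}

\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\s}{\mathfrak s}
\newcommand{\q}{\mathfrak q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
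\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title[Holonomy of tangent sheaves]{Berger's list for the algebraic holonomy of tangent sheaves, with applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the identity components of the algebraic holonomy groups, in the sense of Balaji and Koll\'ar, of polystable tangent sheaves of complex projective varieties with klt singularities. The polarisation is arbitrary, and we assume neither a K\"ahler--Einstein metric nor any positivity of the canonical class. The group is a product of complexified groups from Berger's K\"ahler list, each acting on its own summand. As applications, we show that a simply connected projective manifold with stable tangent bundle is a Hermitian symmetric space unless its holonomy group is $GL_n$, $SL_n$ or $Sp_n$, and we extend the theorem of Kobayashi and Ochiai on conformal structures to klt varieties with polystable tangent sheaf.
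\end{abstract}

\maketitle
\tiny
\tableofcontents
\normalsize

\section{Introduction}

Let $X$ be a normal complex projective variety of dimension $n\ge 2$ and let $H$ be an ample divisor on $X$. When $X$ is smooth and is given a K\"ahler metric, the theorems of de Rham and Berger \cite{Ber} describe the restricted holonomy group. It is a product of groups, each acting irreducibly on its own summand of the tangent space. Each factor is unitary, special unitary or symplectic, or else it is the isotropy group of a Hermitian symmetric space, and then the corresponding factor of the metric is locally symmetric.

Balaji and Koll\'ar \cite{BK} attach to every $H$--polystable reflexive sheaf a reductive group, its {\em algebraic holonomy group}, which records how the tensor powers of the sheaf decompose. For an arbitrary sheaf there is no list like Berger's: every connected semisimple group occurs already on a curve. In \cite{BK} the holonomy group of the tangent bundle is computed for Calabi--Yau manifolds and for homogeneous spaces with irreducible isotropy representation, and the problem of determining it in general is left open.

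If $X$ has a K\"ahler--Einstein metric in the class of $H$, the Bochner principle reduces this problem to Berger's theorem. But polystability of $T_X$ is a much weaker condition. For instance, the blow-up of the plane in a point has stable tangent bundle for suitable $H$. In general the Hermite--Einstein connection on $T_X$ has torsion, and the theorems of de Rham and Berger do not apply to it. We show here that their description of the group nevertheless holds for the algebraic holonomy, for every polarisation.

To state the results we need some terminology. A {\em quasi-\'etale cover} is a finite surjective morphism of normal varieties which is \'etale in codimension one. A connected linear group is of {\em symmetric type} if it is the complexified isotropy representation of an irreducible compact Hermitian symmetric space $S$ of rank at least two. These groups are the images of
\[
\begin{array}{ll}
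GL_p\times GL_q \text{ on } \C^p\otimes\C^q\ \ (p,q\ge2), & \C^*\times SO_p \text{ on } \C^p\ \ (p\ge 3),\\
GL_p \text{ on } S^2\C^p\ \ (p\ge 2), & \C^*\times Spin_{10} \text{ on } \C^{16},\\
GL_p \text{ on } \wedge^2\C^p\ \ (p\ge 4), & \C^*\times E_6 \text{ on } \C^{27}.
\end{array}
\]
We write $D$ for the bounded symmetric domain dual to $S$. We fix a smooth point $x\in X$, put $V=T_xX$, and denote by $G\subset GL(V)$ the algebraic holonomy group of $T_X$.

The first result determines the identity component $G^o$ (see Theorem \ref{product}).

\medskip
\noindent{\sc Theorem 1.} {\it Let $T_X$ be $H$--polystable. Assume that $X$ is klt, or that $K_X\cdot H^{n-1}\ne0$. Then there are decompositions
\[
V=V_0\oplus V_1\oplus\dots\oplus V_m,\qquad G^o=G_1\times\dots\times G_m,
\]
where $G_i$ acts only on $V_i$ and is $GL(V_i)$, $SL(V_i)$, $Sp(V_i)$ or of symmetric type. If $K_X\cdot H^{n-1}\neq0$, then $V_0=0$ and there is no special linear or symplectic factor.}
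\medskip

As in Berger's theorem, a factor of symmetric type has to come from a symmetric space (see Proposition \ref{nozero}, Theorem \ref{compact} and Theorem \ref{noncompact}).

\medskip
\noindent{\sc Theorem 2.} {\it Let $X$ be klt, let $T_X$ be $H$--polystable, and suppose that $G_i$ is of symmetric type, with symmetric spaces $S$ and $D$. Then $K_X\cdot H^{n-1}\neq0$.
\begin{enumerate}
\item If $K_X\cdot H^{n-1}<0$, then a quasi-\'etale cover of $X$ is a product $S\times Y$.
\item If $K_X\cdot H^{n-1}>0$, then the fundamental group of a quasi-\'etale cover of $X$ has an unbounded linear representation. If moreover $X$ is smooth, its universal cover admits a holomorphic submersion to $D$ whose kernel is the sum of the other summands of the tangent bundle.
\end{enumerate}}
\medskip

Let us indicate how the proofs go. Holonomy gives a reduction of the frame bundle to a reductive group. The torsion of a local holomorphic connection on such a reduction can be normalised, and the remaining freedom is the first prolongation $\g^{(1)}$ of the Lie algebra of $G$. The values of the elements of $\g^{(1)}$ span an ideal $\n\subset\g$. This ideal is automatically a product, and its factors are known from Cartan's classification of prolongations. Bundles associated to $\g/\n$ carry global holomorphic connections, and we play this off against polystability to prove that $\g=\n$. A factor of symmetric type gives a bundle of graded simple Lie algebras. When $T_X$ has positive slope, a twisted form of this bundle is flat, and its flat sections are vector fields which split off $S$. When the slope is negative, it is a stable Higgs bundle with vanishing Chern numbers.

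\medskip
\noindent{\bf Applications}: When $G^o$ acts irreducibly, the two theorems describe all the exceptions to full holonomy (see Theorem \ref{irreducible} and Corollary \ref{simply}).

\medskip
\noindent{\sc Theorem 3.} {\it Let $X$ be klt, and suppose that the tangent sheaf of every quasi-\'etale cover of $X$ is stable for the pull-back of $H$. Then one of the following holds:
\begin{enumerate}
\item $G=GL_n$;
\item $K_X$ is torsion and $G^o$ is $SL_n$ or $Sp_n$;
\item $G^o$ is of symmetric type, and $X$ has a Galois quasi-\'etale cover which is either $S$ or a smooth variety with universal cover $D$.
\end{enumerate}
In particular, a simply connected projective manifold whose tangent bundle is stable for some polarisation is either a Hermitian symmetric space of rank at least two, or has holonomy group $GL_n$, $SL_n$ or $Sp_n$.}
\medskip

A second application is Corollary \ref{conformal}. It says that a klt variety of dimension at least three, with polystable tangent sheaf and a conformal structure on its smooth locus, is a finite quotient of an abelian variety, of a quadric, or of a compact quotient of the Lie ball. Kobayashi and Ochiai \cite{KO2} proved this for K\"ahler--Einstein manifolds.

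Several cases of these theorems were known. For klt varieties with $K_X\equiv0$, Theorem 1 is due to Greb, Guenancia and Kebekus \cite{GGK}, who use singular Ricci-flat metrics. When $K_X$ is ample, quotients of bounded symmetric domains have been characterised through their tangent sheaves by Catanese and Di Scala \cite{CD} in the smooth case, and by Patel \cite{Pat} and Graf and Patel \cite{GP} in the klt case. Druel, Guenancia and P\u aun \cite{DGP} prove a splitting theorem for singular K\"ahler--Einstein Fano varieties. The closest result which does not use a metric is the theorem of Hwang and Mok \cite{HM}, that a uniruled projective manifold with a proper irreducible reductive $G$--structure is Hermitian symmetric. It contains Theorem 3 for smooth uniruled $X$. What we add is a classification with no hypothesis on $K_X$ or on rational curves, which allows reducible holonomy and singularities.

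The technique also has precedents. Prolongations are used to study holomorphic $G$--structures in \cite{KO1} and \cite{HM}, and Chern class identities for structures of symmetric type are found in \cite{KO1}. The conformal symplectic group was excluded on K\"ahler manifolds by Istrati \cite{Ist}. The connection in Section 6 is a version, for one summand of the tangent bundle, of the normal Cartan connection of Tanaka and Ochiai \cite{Och}. Uniformisation by Higgs bundles is due to Simpson \cite{Si1}, and we pass to singular varieties as in \cite{GKPT} and \cite{Pat}.

\medskip
\noindent{\bf Outline}: Section 2 recalls the holonomy group and the flatness theorem that we use. Section 3 contains the linear algebra. In Section 4 we construct the normalised connections and compute Chern numbers. Theorem 1 is proved in Section 5. Factors of symmetric type are treated in Section 6 for positive slope and in Section 7 for negative slope. Section 8 gives the applications, and Section 9 records what is left open.

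\section{The holonomy group of a polystable tangent sheaf}

Throughout, $X$ is a normal projective variety over $\C$ of dimension $n\ge2$ whose tangent sheaf is polystable with respect to the ample divisor $H$. Covers of $X$ are polarised by the pull-back of $H$. We write $U$ for the smooth locus of $X$, fix $x\in U$, and put
\[
V=T_xX,\qquad \mu=\mu_H(T_X)=-\tfrac1n\,K_X\cdot H^{n-1}.
\]
We identify an algebraic vector bundle on $U$ with its reflexive extension to $X$. By normality and GAGA, its holomorphic sections over $U$ are algebraic. Resolutions of $X$ are taken to be projective, and isomorphisms over $U$.

\subsubsection{\bf The tensor category}
Reflexive tensor products and finite pull-backs of polystable reflexive sheaves are polystable (see \cite{BK}). So $T^{a,b}=T_U^{\otimes a}\otimes\Omega_U^{\otimes b}$ is polystable of slope $(a-b)\mu$. Consider the finite direct sums of direct summands of the $T^{a,b}$, graded by slope, with the morphisms which preserve the grading. They form a semisimple Tannaka category, with the fibre at $x$ as fibre functor.

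\begin{definition}
The {\em holonomy group} $G\subset GL(V)$ is the Tannaka group of this category.
\end{definition}

This is the group of \cite{BK}; see \cite{Lan} for a recent account. It is reductive, possibly disconnected. The forgetful functor to vector bundles on $U$ defines a reduction $P$ of the frame bundle of $U$ to $G$ (see \cite{DM}). The object which corresponds to a $G$--module $W$ is the associated bundle $P(W)$. Thus:
\begin{enumerate}
\item[(H1)] If $W$ is irreducible, then $P(W)$ is stable.
\item[(H2)] If $W\subset V^{\otimes a}\otimes (V^*)^{\otimes b}$, then $P(W)$ is polystable of slope $(a-b)\mu$. It has no non-zero holomorphic section when this number is negative.
\item[(H3)] A character $\chi$ has finite order if and only if the line bundle $P(\chi)$ on $U$ is torsion.
\end{enumerate}

The next lemma is also contained in \cite{BK}.

\begin{lemma}\label{covers}
The holonomy group $G'$ of a quasi-\'etale cover $f:X'\to X$ satisfies $G^o\subset G'\subset G$. There is such a cover with $G'=G^o$.
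\end{lemma}

\begin{proof}
The map $f$ is \'etale over $U$, so $T_{X'}$ is the reflexive pull-back of $T_X$, and $G'\subset G$. To prove $G^o\subset G'$ we may assume that $f$ is Galois, with group $\Gamma$. Let $W$ be a $G$--module. Then $W^{G'}$ is the fibre of the trivial isotypic component of the slope zero part of $f^*P(W)$. This component descends to a direct summand of $P(W)$ which is associated to a representation of $\Gamma$. Hence $G$ preserves $W^{G'}$ and acts on it through a finite group. Since $G'$ is reductive, it is the stabiliser of a vector in some $G$--module, and we have just seen that $G^o$ fixes this vector.

For the second assertion, normalise $X$ in a connected component of the finite \'etale cover $P/G^o\to U$. The pull-back of $P(\C[G/G^o])$ is trivial, so $G'\subset G^o$.
\end{proof}

\subsubsection{\bf Flat bundles on klt varieties}

\begin{definition}
We call $X$ {\em prepared} if it is klt, $G$ is connected, and every quasi-\'etale cover of $X$ is \'etale.
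\end{definition}

\begin{lemma}\label{prepared}
If $X$ is klt, it has a prepared Galois quasi-\'etale cover. If $X$ is prepared, every finite dimensional complex representation of $\pi_1(U)$ factors through $\pi_1(X)$.
\end{lemma}

\begin{proof}
Quasi-\'etale covers of klt varieties are klt. By \cite[Theorem 1.5]{GKP}, a klt variety has a quasi-\'etale cover all of whose quasi-\'etale covers are \'etale. This property passes to further covers. Apply this to the cover of Lemma \ref{covers} and take the Galois closure over $X$.

If $X$ is prepared, the kernel of the surjection $\pi_1(U)\to\pi_1(X)$ dies in every finite quotient of $\pi_1(U)$. Finitely generated linear groups are residually finite, by Malcev's theorem, so the kernel dies in every linear representation.
\end{proof}

Outside a closed subset of codimension at least three, a klt variety has only quotient singularities \cite[Proposition 9.3]{GKKP}. A general complete intersection surface of members of $|kH|$, $k\gg0$, is therefore a compact orbifold, on which a reflexive sheaf $\cE$ induces an orbifold bundle. The second Chern character number of this bundle, divided by $k^{n-2}$, is denoted by $\widehat{ch}_2(\cE)\cdot H^{n-2}$.

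We use the following theorem of Greb, Kebekus, Peternell and Taji \cite[Theorem 5.1 and Proposition 3.17]{GKPT}. It is due to Simpson \cite{Si1} for smooth $X$, and to Lu and Taji \cite{LT} when $\theta=0$.

\begin{theorem}\label{harmonic}
Let $X$ be prepared, and let $(\cE,\theta)$ be a polystable algebraic Higgs bundle on $U$ with $\deg\cE=0$ and $\widehat{ch}_2(\cE)\cdot H^{n-2}=0$. Then $(\cE,\theta)$ underlies a harmonic bundle on $U$, and the reflexive extension of $\cE$ to $X$ is locally free.
\end{theorem}

In particular, when $\theta=0$ the bundle $\cE$ is defined by a unitary representation of $\pi_1(U)$, and hence of $\pi_1(X)$ by Lemma \ref{prepared}.

\section{Prolongations of reductive Lie algebras}

For a Lie algebra $\h\subset\mathfrak{gl}(W)$, the first two prolongations are
\begin{align*}
\h^{(1)}&=\{A\in\Hom(W,\h)\mid A(u)v=A(v)u\},\\
\h^{(2)}&=\{\Pi\in\Hom(W,\h^{(1)})\mid \Pi(u)(v)=\Pi(v)(u)\}.
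\end{align*}

\subsubsection{\bf The irreducible case}
A group of symmetric type comes from a grading
\[
\s=\s_{-1}\oplus\s_0\oplus\s_1
\]
of a complex simple Lie algebra, with $\s_0\ne\mathfrak{gl}(\s_{-1})$. It is the connected subgroup of $GL(\s_{-1})$ with Lie algebra $\s_0$, and it acts on $\s$ by graded automorphisms. There is an element $Z\in\s_0$ with $\ad Z=j$ on $\s_j$, so the group contains the scalars. The modules $\s_{\pm1}$ are irreducible and dual to each other under the Killing form $B$, and $[\s_1,\s_{-1}]=\s_0$. The space $S$ is the variety of parabolic subalgebras conjugate to $\q=\s_0\oplus\s_1$.

We recall the classification of Cartan \cite{Car} and Kobayashi and Nagano \cite{KN}.

\begin{theorem}\label{cartan}
Let $\h\subset\mathfrak{gl}(W)$ be an irreducible complex Lie algebra with $\h^{(1)}\neq0$. Then one of the following holds:
\begin{enumerate}
\item $\h$ is $\mathfrak{gl}(W)$ or $\mathfrak{sl}(W)$;
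\item $\dim W\ge4$, $\h$ is $\mathfrak{sp}(W)$ or $\C\oplus\mathfrak{sp}(W)$, and $\h^{(1)}=\mathfrak{sp}(W)^{(1)}$;
\item $W=\s_{-1}$ and $\h=\s_0$ is of symmetric type. In this case $\h^{(1)}=\s_1$, where $\xi\in\s_1$ acts by $u\mapsto[\xi,u]$, and $\h^{(2)}=0$.
\end{enumerate}
\end{theorem}

\subsubsection{\bf The ideal spanned by the prolongation}

\begin{proposition}\label{ideal}
Let $G\subset GL(V)$ be a connected reductive group with Lie algebra $\g$. Let $\n\subset\g$ be the span of the elements $A(u)$ with $A\in\g^{(1)}$ and $u\in V$. Then there are $G$--invariant decompositions
\[
V=V_0\oplus V_1\oplus\dots\oplus V_m,\qquad \n=\n_1\oplus\dots\oplus\n_m
\]
with the following properties for $i\geq1$.
\begin{enumerate}
\item $V_i$ is irreducible, and $\n_i$ acts only on $V_i$.
\item $\n_i$ is non-zero, and is $\mathfrak{gl}(V_i)$, $\mathfrak{sl}(V_i)$, $\mathfrak{sp}(V_i)$ or of symmetric type.
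\item The image of $\g$ in $\mathfrak{gl}(V_i)$ lies in $\n_i+\C\cdot\mathrm{id}$.
\item Suppose that $\n_i=\s_0$ is of symmetric type, and let $\omega:V\to V_i=\s_{-1}$ be the projection. For every $A\in\g^{(1)}$ there is a unique $\xi\in\s_1$ with $A(u)|_{V_i}=[\xi,\omega(u)]$ for all $u\in V$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $V$ as a direct sum of irreducible submodules $W_j$. Let $A\in\g^{(1)}$, $u\in W_j$ and $v\in W_l$, with $j\neq l$. Then
\[
A(u)v=A(v)u\in W_l\cap W_j=0.
\]
So $A(u)$ acts only on $W_j$. Let $\n_j$ be the span of these elements, for $u\in W_j$ and all $A$. It is an ideal of $\g$, because $\g^{(1)}$ and $W_j$ are $G$--invariant, and $\n=\bigoplus\n_j$. Let $V_0$ be the sum of those $W_j$ with $\n_j=0$, and call the others $V_1,\dots,V_m$. This gives (1).

Let $\g_i$ be the image of $\g$ in $\mathfrak{gl}(V_i)$. Restriction maps $\g^{(1)}$ onto a non-zero submodule of $\g_i^{(1)}$, whose values span the ideal $\n_i$. We apply Theorem \ref{cartan} to $\g_i$. In the first case $\n_i$ is $\mathfrak{gl}(V_i)$ or $\mathfrak{sl}(V_i)$, since the scalars have zero prolongation when $\dim V_i\ge2$. In the second case $\n_i=\mathfrak{sp}(V_i)$. In the third case the submodule is all of $\s_1$, by irreducibility, and so $\n_i=[\s_1,\s_{-1}]=\s_0=\g_i$. This proves (2), (3) and (4).
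\end{proof}

\subsubsection{\bf Two facts on graded simple Lie algebras}

\begin{lemma}\label{killing}
For $\xi,\eta\in\s_1$, the form $B([\xi,u],[\eta,v])$ is symmetric in $u,v\in\s_{-1}$.
\end{lemma}

\begin{proof}
It equals $-B(\xi,[u,[v,\eta]])$, and $[u,v]=0$.
\end{proof}

\begin{lemma}\label{subspace}
Let $\mathfrak a=\mathfrak a_{-1}\oplus\mathfrak a_0\oplus\mathfrak a_1$ be a non-zero proper graded subspace of $\s$ with $[\s_{-1},\mathfrak a]\subset\mathfrak a$. Then $\dim\mathfrak a_1<\dim\mathfrak a_{-1}$.
\end{lemma}

\begin{proof}
Choose a compact real form of $\s$ whose conjugation $\sigma$ satisfies $\sigma Z=-Z$. For the Hermitian product $\langle a,b\rangle=-B(a,\sigma b)$, the $\s_j$ are orthogonal and $(\ad a)^*=-\ad\sigma a$. Let $(e_\alpha)$ be an orthonormal basis of $\s_{-1}$, and put $\theta_\alpha=\ad e_\alpha$. For $y\in\s_0$ we have
\[
B\Big(y,\sum_\alpha[e_\alpha,\sigma e_\alpha]\Big)=-\sum_\alpha\langle[y,e_\alpha],e_\alpha\rangle=-\tr_{\s_{-1}}(y)=\tfrac12B(y,Z).
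\]
Hence $\sum[e_\alpha,\sigma e_\alpha]=Z/2$, that is, $\sum[\theta_\alpha^*,\theta_\alpha]=\frac12\ad Z$.

Let $\pi$ be the orthogonal projection to $\mathfrak a$. By hypothesis $\theta_\alpha\pi=\pi\theta_\alpha\pi$. In terms of Hilbert--Schmidt norms,
\begin{align*}
\tfrac12(\dim\mathfrak a_1-\dim\mathfrak a_{-1})&=\sum_\alpha\big(\|\theta_\alpha\pi\|^2-\|\theta_\alpha^*\pi\|^2\big)\\
&=-\sum_\alpha\|(1-\pi)\theta_\alpha^*\pi\|^2 .
\end{align*}
If this vanishes, then $\mathfrak a$ is invariant under $\s_1$ as well as $\s_{-1}$. It is then an ideal, which contradicts the simplicity of $\s$.
\end{proof}

\section{Normalised connections and Chern numbers}

In this section the holonomy group $G$ is connected. We keep the notation of Proposition \ref{ideal}.

\subsubsection{\bf Normalising the torsion}
The map
\[
\delta:\Hom(V,\g)\to\Hom(\wedge^2V,V),\qquad \delta A(u,v)=A(u)v-A(v)u,
\]
has kernel $\g^{(1)}$. Since $G$ is reductive, we can fix a $G$--invariant complement $C$ to its image.

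\begin{definition}
A holomorphic connection on $P$, over an analytic open subset of $U$, is {\em normalised} if its torsion is a section of $P(C)$.
\end{definition}

Adding a section $A$ of $P(\Hom(V,\g))$ to a connection adds $\delta A$ to its torsion. This gives the following lemma.

\begin{lemma}\label{torsor}
Normalised connections exist locally. Any two of them differ by a section of $P(\g^{(1)})$. Their torsions agree, and define a global section of $P(C)\subset\Omega^2_U\otimes T_U$.
\end{lemma}

\subsubsection{\bf Vanishing of Chern numbers}

\begin{proposition}\label{chern}
Let $W$ be a $G$--module of one of the following kinds:
\begin{enumerate}
\item $\n$ acts trivially on $W$;
\item $W=\s$ is the graded Lie algebra of a factor $\n_i$ of symmetric type.
\end{enumerate}
Then $\deg P(W)=0$. If $X$ is klt, then also $\widehat{ch}_2(P(W))\cdot H^{n-2}=0$.
\end{proposition}

\begin{proof}
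In the second case $\s$ is a $G$--module by Proposition \ref{ideal}(3). In both cases, for all $A,A'\in\g^{(1)}$,
\begin{equation}\label{null}
\tr_WA(u)=0,\qquad \tr_W\big(A(u)A'(v)\big)=\tr_W\big(A(v)A'(u)\big).
\end{equation}
This is clear in the first case. In the second it follows from Proposition \ref{ideal}(4) and Lemma \ref{killing}.

Glue local normalised connections by a partition of unity. We obtain a $C^\infty$ connection on $P$. Locally it has the form $\Gamma+A$, where $\Gamma$ is a normalised holomorphic connection and $A$ is a $C^\infty$ section of $P(\g^{(1)})$, viewed as a form of type $(1,0)$. Its curvature $F$ has only components of types $(2,0)$ and $(1,1)$. In a holomorphic trivialisation of $P$,
\[
F^{1,1}=\bar\partial A=\sum_k d\bar z_k\wedge A_k,
\]
where each $A_k=\partial A/\partial\bar z_k$ is again a section of $P(\g^{(1)})$. By (\ref{null}), the forms $\tr_WA_k$ and $\tr_W(A_k\wedge A_l)$ vanish. So $\tr_WF$ has no component of type $(1,1)$, and $\tr_W(F\wedge F)$ has none of type $(2,2)$. Integrating the first form over a general complete intersection curve, which lies in $U$, we get $\deg P(W)=0$.

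Now let $X$ be klt. Regard the locus $X^\circ$ of quotient singularities as an orbifold, with smooth charts $M\to X^\circ$ which are \'etale in codimension one. The bundle $P$ induces a reduction to $G$ of the frame bundle of $M$, outside an analytic subset of codimension at least two. Locally such a reduction is a holomorphic map to $GL(V)/G$. This variety is affine because $G$ is reductive, so the reduction extends over $M$ by Hartogs' theorem. The extension is invariant under the finite group of the chart.

Lemma \ref{torsor} therefore holds on the charts. After averaging over the finite groups, the construction above gives an orbifold connection over $X^\circ$ with the same properties. The number $\widehat{ch}_2(P(W))\cdot H^{n-2}$ is a multiple of the integral of $\tr_W(F\wedge F)$ over a compact complex orbifold surface in $X^\circ$. This integral is zero for reasons of type.
\end{proof}

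\section{The product decomposition of the holonomy group}

We now prove that $\g=\n$. When $\mu\neq0$ this follows quickly from Proposition \ref{chern}. When $\mu=0$ we have to control flat summands of the tangent sheaf, and we begin with two lemmas for this purpose.

\subsubsection{\bf Flat summands}

\begin{lemma}\label{special}
If $\mu=0$, every finite dimensional complex representation of $\pi_1(X)$ has virtually abelian image.
\end{lemma}

\begin{proof}
Let $\tilde X$ be a resolution. Campana \cite[Theorems 2.27 and 7.8]{Cam} proves the conclusion for $\pi_1(\tilde X)$, provided that for no $p>0$ does $\Omega^p_{\tilde X}$ contain an invertible subsheaf $L$ of Iitaka dimension $p$. Suppose that there is such an $L$. A power of $L|_U$ has two independent sections. Their ratio has a zero along a divisor of $X$, so $L|_U$ has positive degree. This contradicts the semistability of $\Omega^p_U$, which has slope zero. Finally, $\pi_1(\tilde X)\to\pi_1(X)$ is surjective.
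\end{proof}

The argument for the next lemma is the one used by Loray, Pereira and Touzet \cite{LPT} for foliations with numerically trivial canonical class.

\begin{lemma}\label{torsion}
Let $X$ be klt and let $\cV$ be an algebraic direct summand of $T_U$. Suppose that $\det\cV\simeq L|_U$ for a unitary flat line bundle $L$ on $X$. Then $\det\cV$ is torsion.
\end{lemma}

\begin{proof}
Let $k$ be the rank of $\cV$, and pull $L$ back to a resolution $\tilde X$. The projection to $\cV$ and the inclusion of $\cV$ give sections
\[
\alpha\in H^0(U,\Omega^k\otimes L),\qquad v\in H^0(U,\wedge^kT\otimes L^{-1}),\qquad\langle\alpha,v\rangle=1.
\]
Forms on the smooth locus of a klt variety extend to a resolution \cite[Theorem 1.4]{GKKP}. Since $L$ is locally trivial on $X$, the section $\alpha$ extends to $\tilde X$.

Let $h=h^0(\tilde X,\Omega^k\otimes L)$, and consider the reduced subscheme
\[
\Sigma=\{M\in\Pic^\tau(\tilde X)\mid h^0(\tilde X,\Omega^k\otimes M)\ge h\}.
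\]
By a theorem of Simpson \cite{Si2} (see also \cite{Wan}), $\Sigma$ is a finite union of translates of abelian subvarieties by torsion points. So it is enough to show that $L$ is an isolated point of $\Sigma$.

The function $h^0(\Omega^k\otimes M)$ is constant on $\Sigma$ near $L$. By Grauert's theorem, $\alpha$ extends to a family of sections $\alpha_M$ for $M\in\Sigma$ near $L$. The section $\langle\alpha_M,v\rangle$ of $M\otimes L^{-1}$ over $U$ is then non-zero at $x$. It has no zeros on $U$, because $M\otimes L^{-1}$ has degree zero. Hence $M\otimes L^{-1}\simeq\cO(E)$ for an exceptional divisor $E$. As $E$ is numerically trivial, the negativity lemma gives $E=0$. Thus $M=L$.
\end{proof}

\subsubsection{\bf The classification}

\begin{theorem}\label{product}
Assume that $X$ is klt or that $\mu\neq0$. Then $\g=\n$, in the notation of Proposition \ref{ideal} applied to $G^o$. Consequently $G^o=G_1\times\dots\times G_m$, where $G_i$ acts only on $V_i$ and is $GL(V_i)$, $SL(V_i)$, $Sp(V_i)$ or of symmetric type. If $\mu\ne0$, then $V_0=0$ and no $G_i$ is special linear or symplectic.
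\end{theorem}

\begin{proof}
By Lemma \ref{covers} we may assume that $G$ is connected. Let $I$ be the set of indices for which $\n_i$ is $\mathfrak{sl}(V_i)$ or $\mathfrak{sp}(V_i)$, and put
\[
W=V_0\oplus\bigoplus_{i\in I}\det V_i .
\]
The ideal $\n$ acts trivially on $W$. By Proposition \ref{ideal}(3), every element of $\g$ is congruent modulo $\n$ to one which is a scalar on $V_i$ for $i\in I$, and is zero on the other $V_i$ with $i\ge1$. So $\g/\n$ acts faithfully on $W$. We must show that this action is trivial.

Let $\mu\neq0$. Proposition \ref{chern} shows that $P(V_0)$ and the $P(V_i)$ with $i\in I$ have degree zero. But every non-zero direct summand of $T_X$ has slope $\mu$. Hence $V_0=0$ and $I=\emptyset$, so that $W=0$.

Let $\mu=0$. By Lemma \ref{prepared} we may assume that $X$ is prepared. Let $W'$ be an irreducible summand of $W$. By Proposition \ref{chern} and Theorem \ref{harmonic}, $P(W')$ comes from a unitary representation of $\pi_1(X)$. By Lemma \ref{special} it becomes a sum of line bundles on a finite \'etale cover. On the other hand it remains stable there, since the holonomy group of the cover is still $G$. So $\dim W'=1$.

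It follows that $W$ is a sum of characters $\chi$, each of which is the determinant of a direct summand of $V$, and for each of which $P(\chi)$ is unitary flat on $X$. By Lemma \ref{torsion} and (H3) these characters have finite order. They are trivial, because $G$ is connected.
\end{proof}

\begin{proposition}\label{nozero}
If $X$ is klt and $\mu=0$, then no factor $G_i$ is of symmetric type.
\end{proposition}

\begin{proof}
We may assume that $X$ is prepared. Let $\s$ belong to a factor of symmetric type. The bundle $P(\s)$ is polystable of slope zero by (H2). By Proposition \ref{chern} and Theorem \ref{harmonic} it is unitary flat on $X$. A holomorphic endomorphism of a unitary flat bundle on $X$ is parallel, as one sees on a resolution. So the direct summand $P(V_i)$ is unitary flat too. By Lemma \ref{torsion} and (H3), the character $\det V_i$ has finite order. This is impossible, since $G_i$ contains the scalars.
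\end{proof}

\section{Factors of symmetric type in positive slope}

In this section and the next, $X$ is prepared and $G_i$ is a factor of symmetric type, with graded Lie algebra $\s$. We put
\[
\cS=P(\s)=\cS_{-1}\oplus\cS_0\oplus\cS_1,\qquad\cV=\cS_{-1}\subset T_U .
\]
This is a bundle of graded Lie algebras, and $\cS_j$ is polystable of slope $-j\mu$. We regard the projection $\omega:T_U\to\cV$ as a one-form with values in $\cS_{-1}$.

\subsubsection{\bf A flat bundle of Lie algebras}

\begin{proposition}\label{flat}
Let $\mu>0$. Then $\cV$ is involutive. Moreover, there is a holomorphic bundle of Lie algebras $\cA$ on $U$, locally isomorphic to $\cS$, with
\begin{enumerate}
\item a subbundle $\cA^0$, which corresponds locally to $\cS_0\oplus\cS_1$, and an identification $\cA/\cA^0=\cV$;
\item a flat connection $\nabla$ which preserves the bracket and satisfies $\nabla_ta\equiv[\omega(t),a]$ modulo $\cA^0$, for all local sections $a$ of $\cA^0$.
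\end{enumerate}
\end{proposition}

\begin{proof}
Choose normalised connections $\Gamma_a$ on the members $U_a$ of an open cover of $U$. Their torsion is a global section of $\Omega^2_U\otimes T_U$, which has slope $-\mu<0$. So they are torsion free. They preserve the summands of $T_U$. It follows that $\cV$ is involutive and that $d_{\Gamma_a}\omega=0$.

For a one-form $\Pi$ with values in $\cS_1$, consider the connection
\[
\Gamma_a+\ad\omega+\ad\Pi
\]
on $\cS|_{U_a}$. It preserves the bracket. Let $R_a$ be the $\cS_0$--valued form giving the curvature of $\Gamma_a$ on $\cS$. Since $\s_{\pm1}$ are abelian and $d_{\Gamma_a}\omega=0$, the curvature of the new connection is given by the two-form
\begin{equation}\label{curv}
\big(R_a+[\omega\wedge\Pi]\big)+d_{\Gamma_a}\Pi ,
\end{equation}
whose two terms take values in $\cS_0$ and $\cS_1$. Here
\[
[\omega\wedge\Pi](u,v)=[\omega(u),\Pi(v)]-[\omega(v),\Pi(u)].
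\]

The map $\Pi\mapsto[\omega\wedge\Pi]$ from $\Hom(V,\s_1)$ to $\Hom(\wedge^2V,\s_0)$ is injective. Indeed, let $\Pi$ be in the kernel. If $\omega(v)=0$, then $[\s_{-1},\Pi(v)]=0$, so $\Pi(v)=0$. The restriction of $\Pi$ to $\s_{-1}$ lies in $\s_0^{(2)}$, which is zero. Fix a $G$--invariant complement $C'$ to the image of this map. There is then a unique $\Pi=\Pi_a$ for which the first term of (\ref{curv}) lies in $P(C')$. Call the resulting connection $\nabla_a$.

By Lemma \ref{torsor} and Proposition \ref{ideal}(4), there are unique sections $\xi_{ab}$ of $\cS_1$ on $U_a\cap U_b$ such that $\Gamma_b=\Gamma_a-\ad[\xi_{ab},\omega]$ on $\cS$. They form a cocycle, and so do the automorphisms $g_{ab}=\exp(\ad\xi_{ab})$. Writing $\xi=\xi_{ab}$, we have
\[
g_{ab}^{-1}\circ\nabla_a\circ g_{ab}=\Gamma_b+\ad\omega+\ad\Big(\Pi_a+d_{\Gamma_a}\xi+\tfrac12[\xi,[\xi,\omega]]\Big).
\]
The curvature form of this connection is obtained from that of $\nabla_a$ by applying $g_{ab}^{-1}$. As (\ref{curv}) has no component in $\cS_{-1}$, its component in $\cS_0$ is unchanged, and so still lies in $P(C')$. By uniqueness, $g_{ab}^{-1}\circ\nabla_a\circ g_{ab}=\nabla_b$.

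Glue the bundles $\cS|_{U_a}$ by the $g_{ab}$. We obtain a bundle $\cA$ with a connection $\nabla$. The $g_{ab}$ preserve the filtration $\cS_1\subset\cS_0\oplus\cS_1\subset\cS$ and act trivially on its graded pieces. This gives all the assertions except flatness.

The first terms of (\ref{curv}) define a global section of $\Omega^2_U\otimes\cS_0$. This bundle has slope $-2\mu$, so they vanish. The second terms then define a global section of $\Omega^2_U\otimes\cS_1$, which has slope $-3\mu$, so they vanish as well.
\end{proof}

\subsubsection{\bf Splitting off the symmetric space}

\begin{lemma}\label{nocovers}
If $\mu>0$, every finite dimensional complex representation of $\pi_1(U)$ is trivial.
\end{lemma}

\begin{proof}
By (H2), a resolution $\tilde X$ has no non-zero holomorphic forms of positive degree, so $\chi(\cO_{\tilde X})=1$. The same holds for $\tilde X\times_XX'$, for every connected finite \'etale cover $X'\to X$. Since $\chi(\cO)$ is multiplicative in \'etale covers, such a cover has degree one. So $\pi_1(X)$ has no non-trivial finite quotient. Now use Lemma \ref{prepared} and Malcev's theorem.
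\end{proof}

\begin{theorem}\label{compact}
If $\mu>0$, then $X\simeq S\times Y$ for a normal projective variety $Y$, and $\cV$ is the pull-back of $T_S$.
\end{theorem}

\begin{proof}
By Lemma \ref{nocovers} the flat bundle $\cA$ is trivial. Identify its Lie algebra of flat sections with $\s$, in such a way that $\cA^0_x=\q$. As $U$ is connected, we get a holomorphic map
\[
\varphi:U\to S,\qquad y\mapsto\cA^0_y\subset\s .
\]
The tangent space of $S$ at $\varphi(y)$ is $\s/\cA^0_y=\cV_y$. Proposition \ref{flat}(2) says that $d\varphi=\omega$.

For $s\in\s$, let $\bar s$ be its image in $\cA/\cA^0=\cV$. This is the unique vector field in $\cV$ which lifts the vector field defined by $s$ on $S$. Since $\cV$ is involutive, the fields $\bar s$ satisfy the same bracket relations as the fields on $S$. They belong to $H^0(X,T_X)$, which is the Lie algebra of the algebraic group $\Aut^o(X)$. As $\s$ is semisimple, they integrate to an algebraic action on $X$ of the simply connected group $\mathbf S$ with Lie algebra $\s$. This action preserves $U$, and $\varphi$ is equivariant.

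Let $Q\subset\mathbf S$ be the parabolic subgroup with Lie algebra $\q$, so that $S=\mathbf S/Q$. The stabiliser of $y\in U$ has Lie algebra $\varphi(y)$. As $Q$ is connected, the fibre $F=\varphi^{-1}(\q)$ is the fixed locus of $Q$ in $U$. The morphism
\[
S\times F\to U,\qquad (gQ,y)\mapsto gy,
\]
is bijective by equivariance, and hence is an isomorphism. In particular $F$ is irreducible.

Let $Y$ be the normalisation of the closure of $F$ in $X$. The group $Q$ fixes this closure pointwise, so the same formula defines a birational morphism $\psi:S\times Y\to X$. Since $H^1(S,\cO_S)=0$, we can write $\psi^*\cO(H)=H_S\boxtimes H_Y$. The map $\psi$ is finite on $S\times\{x\}$ and on $\{Q\}\times Y$, so $H_S$ and $H_Y$ are ample. Therefore $\psi$ is finite. As $X$ is normal, $\psi$ is an isomorphism. The orbits of $\mathbf S$ in $U$ have tangent bundle $\cV$, which gives the last assertion.
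\end{proof}

\section{Factors of symmetric type in negative slope}

We keep the notation of Section 6. The form $\theta=\ad\omega$ is a Higgs field on $\cS$, because $\s_{-1}$ is abelian. It maps $\cS_j$ to $\cS_{j-1}\otimes\Omega_U$.

\begin{proposition}\label{higgs}
If $\mu<0$, the Higgs bundle $(\cS,\theta)$ is stable.
\end{proposition}

\begin{proof}
Let $\cF\subset\cS$ be a saturated $\theta$--invariant subsheaf, non-zero and of smaller rank. Filter it by its intersections with the subbundles $\bigoplus_{l\ge j}\cS_l$. The graded pieces are subsheaves $\cF_j\subset\cS_j$, say of rank $r_j$, and $\theta$ maps $\cF_j$ to $\cF_{j-1}\otimes\Omega_U$. Since $\omega$ is surjective, their fibres at a general point form a subspace as in Lemma \ref{subspace}. So $r_1<r_{-1}$. By the semistability of the $\cS_j$,
\[
\deg\cF=\sum_j\deg\cF_j\le(r_1-r_{-1})\,|\mu|<0=\deg\cS .\qedhere
\]
\end{proof}

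We also need the principal bundle form of Simpson's theorem \cite[Sections 8 and 9]{Si1}. Let $K_\C\subset GL(\s_{-1})$ be a group of symmetric type, with domain $D$.

\begin{theorem}\label{simpson}
Let $M$ be a polarised projective manifold, $P_0$ a holomorphic principal $K_\C$--bundle on $M$, and $\omega:T_M\to P_0(\s_{-1})$ a homomorphism. Suppose that the Higgs bundle $(P_0(\s),\ad\omega)$ is stable and that its second Chern number with respect to the polarisation is zero. Then there are a homomorphism $\pi_1(M)\to\Aut(D)$ and an equivariant holomorphic map $\varphi$ from the universal cover of $M$ to $D$, such that $\varphi^*T_D$ is the pull-back of $P_0(\s_{-1})$ and $d\varphi=\omega$.
\end{theorem}

\begin{theorem}\label{noncompact}
Let $\mu<0$.
\begin{enumerate}
\item The reflexive extension of $\cV$ to $X$ is locally free, and $\pi_1(X)$ has an unbounded linear representation.
\item If $X$ is smooth, there is an equivariant holomorphic submersion from its universal cover to $D$, whose kernel is the pull-back of $\ker\omega$.
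\item If $\cV=T_U$, then $X$ is smooth and its universal cover is $D$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) By Propositions \ref{chern} and \ref{higgs}, Theorem \ref{harmonic} applies to $(\cS,\theta)$. So the extension of $\cS$ is locally free, and the same holds for its direct summand $\cV$. The monodromy of the harmonic bundle factors through $\pi_1(X)$ by Lemma \ref{prepared}.

Suppose that the monodromy is bounded. The flat bundle then has a parallel metric, which is harmonic with zero Higgs field. On a compact curve, the Higgs field of a semisimple flat bundle does not depend on the choice of harmonic metric. So $\theta$ vanishes on the tangent lines of every smooth complete curve in $U$. Since $\omega\ne0$, this fails for a general complete intersection curve.

(2) Apply Theorem \ref{simpson} to the $G_i$--bundle induced by $P$.

(3) By (1), $T_X$ is locally free. A klt variety with locally free tangent sheaf is smooth \cite[Theorem 6.1]{GKKP}. The map $\varphi$ of (2) is now a local biholomorphism. The pull-back of the Bergman metric descends to the compact manifold $X$, so it is complete. Hence $\varphi$ is a covering map, and it is an isomorphism because $D$ is simply connected.
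\end{proof}

Theorem 2 follows from Proposition \ref{nozero}, Theorem \ref{compact} and Theorem \ref{noncompact}, applied to a prepared cover. Note that this cover is \'etale when $X$ is smooth.

\section{Stable tangent sheaves and conformal structures}

\subsubsection{\bf Irreducible holonomy}

\begin{theorem}\label{irreducible}
Let $X$ be klt, and suppose that every quasi-\'etale cover of $X$ has stable tangent sheaf. Then one of the following holds:
\begin{enumerate}
\item $G=GL_n$;
\item $K_X$ is torsion and $G^o$ is $SL_n$ or $Sp_n$;
\item $G^o$ is of symmetric type, and a Galois quasi-\'etale cover of $X$ is either $S$ or a smooth variety with universal cover $D$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $X'\to X$ be a prepared Galois cover. Its holonomy group is $G^o$, which acts irreducibly because $T_{X'}$ is stable. As $n\ge2$, Theorem \ref{product} gives $V_0=0$ and $m=1$. If $G^o=GL_n$, then $G=GL_n$. If $G^o$ is $SL_n$ or $Sp_n$, the determinant has finite order on $G$, and $K_X$ is torsion by (H3).

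Otherwise $G^o$ is of symmetric type, and $\mu\ne0$ by Proposition \ref{nozero}. If $\mu>0$, then $X'\simeq S$ by Theorem \ref{compact}. If $\mu<0$, apply Theorem \ref{noncompact}(3) to $X'$.
\end{proof}

\begin{corollary}\label{simply}
Let $X$ be a simply connected projective manifold, or more generally a klt variety with simply connected smooth locus. Suppose that $T_X$ is stable for some polarisation, and that $X$ is not a Hermitian symmetric space of rank at least two. Then $G$ is $SL_n$ or $Sp_n$ if $K_X$ is trivial, and $G=GL_n$ otherwise. In particular all reflexive symmetric powers of $T_X$ are stable.
\end{corollary}

\begin{proof}
The variety $X$ has no non-trivial quasi-\'etale cover, so $G$ is connected and Theorem \ref{irreducible} applies. Since $X$ is compact and simply connected, its universal cover is not $D$. Thus $G$ is $GL_n$, $SL_n$ or $Sp_n$, and the determinant is trivial on $G$ exactly when $K_X$ is trivial. The modules $S^kV$ are irreducible for each of these groups, so the last assertion follows from (H1).
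\end{proof}

\subsubsection{\bf Conformal structures}
By a conformal structure on $U$ we mean an algebraic line bundle $L$ on $U$ together with a section $q$ of $S^2\Omega_U\otimes L$ which is non-degenerate at every point.

\begin{corollary}\label{conformal}
Let $X$ be klt of dimension $n\ge3$, with $T_X$ polystable for some polarisation. Suppose that $U$ has a conformal structure. Then a Galois quasi-\'etale cover of $X$ is an abelian variety, a smooth quadric, or a smooth variety whose universal cover is the Lie ball, the domain dual to the quadric.
\end{corollary}

\begin{proof}
We may assume that $X$ is prepared. The discriminant of $q$ trivialises $K_U^{\otimes 2}\otimes L^{\otimes n}$. So the subbundle $L^{-1}\subset S^2\Omega_U$ has slope $-2\mu$, and it is a direct summand by polystability. Hence $\g$ lies in the conformal algebra $\mathfrak{co}(V,q)$. The prolongation of this algebra is $V^*$, where $\xi\in V^*$ corresponds to
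\[
A_\xi(u)v=\xi(u)v+\xi(v)u-q(u,v)\,\xi^\sharp
\]
and $\xi^\sharp$ is the vector dual to $\xi$ under $q$.

If $G$ is trivial, then $T_X$ is free. So $X$ is smooth by \cite[Theorem 6.1]{GKKP}, and it is an abelian variety.

Otherwise, by Theorem \ref{product}, there is a factor $G_1$. Its prolongation contains a non-zero element $A_\xi$, and all the vectors $A_\xi(u)v$ lie in $V_1$. These vectors span $V$. Indeed, since $n\ge3$, the hyperplane $\ker\xi$ contains a non-isotropic vector $u$, and $A_\xi(u)u$ is a non-zero multiple of $\xi^\sharp$. The span therefore contains all the vectors $\xi(u)v+\xi(v)u$, and these span $V$.

So $V=V_1$ is irreducible. The non-zero submodule $\g^{(1)}$ of $V^*$ is then all of $V^*$, and its values span $\mathfrak{co}(V,q)$. Thus $G$ is the group of symmetric type attached to the quadric, and Theorem \ref{irreducible} completes the proof.
\end{proof}

\section{Concluding remarks}

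\begin{remark}
No group can be removed from the list. The general linear groups occur for projective spaces. The special linear and symplectic groups occur for Calabi--Yau and hyperk\"ahler manifolds, and each group of symmetric type occurs for its space $S$ (see \cite{BK}).
\end{remark}

\begin{remark}
For $K_X\equiv0$, Theorem \ref{product} gives a proof of the algebraic form of the classification in \cite{GGK} which does not use singular Ricci-flat metrics.
\end{remark}

\begin{remark}
Three points are not settled here. We do not describe the finite group $G/G^o$. We do not know whether Theorem \ref{product} holds for $\mu=0$ when the singularities are worse than klt. Finally, in Theorem \ref{noncompact}(2) we do not prove that $D$ splits off the universal cover when $\cV\neq T_X$.
\end{remark}

\begin{thebibliography}{GKKP}

\bibitem[BK]{BK} V. Balaji and J. Koll\'ar, Holonomy groups of stable vector bundles, {\it Publ. Res. Inst. Math. Sci.} {\bf 44} (2008), 183--211.

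\bibitem[Ber]{Ber} M. Berger, Sur les groupes d'holonomie homog\`ene des vari\'et\'es \`a connexion affine et des vari\'et\'es riemanniennes, {\it Bull. Soc. Math. France} {\bf 83} (1955), 279--330.

\bibitem[Cam]{Cam} F. Campana, Orbifolds, special varieties and classification theory, {\it Ann. Inst. Fourier} {\bf 54} (2004), 499--630.

\bibitem[Car]{Car} \'E. Cartan, Les groupes de transformations continus, infinis, simples, {\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 26} (1909), 93--161.

\bibitem[CD]{CD} F. Catanese and A. J. Di Scala, A characterization of varieties whose universal cover is a bounded symmetric domain without ball factors, {\it Adv. Math.} {\bf 257} (2014), 567--580.

\bibitem[DM]{DM} P. Deligne and J. S. Milne, Tannakian categories, in {\it Hodge cycles, motives, and Shimura varieties}, Lecture Notes in Math. {\bf 900}, Springer, 1982, 101--228.

\bibitem[DGP]{DGP} S. Druel, H. Guenancia and M. P\u aun, A decomposition theorem for $\mathbb Q$-Fano K\"ahler--Einstein varieties, {\it C. R. Math. Acad. Sci. Paris} {\bf 362} (2024).

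\bibitem[GP]{GP} P. Graf and A. Patel, Uniformization of klt pairs by bounded symmetric domains, preprint, 2024.

\bibitem[GGK]{GGK} D. Greb, H. Guenancia and S. Kebekus, Klt varieties with trivial canonical class: holonomy, differential forms, and fundamental groups, {\it Geom. Topol.} {\bf 23} (2019), 2051--2124.

\bibitem[GKKP]{GKKP} D. Greb, S. Kebekus, S. J. Kov\'acs and T. Peternell, Differential forms on log canonical spaces, {\it Publ. Math. IH\'ES} {\bf 114} (2011), 87--169.

\bibitem[GKP]{GKP} D. Greb, S. Kebekus and T. Peternell, \'Etale fundamental groups of Kawamata log terminal spaces, flat sheaves, and quotients of abelian varieties, {\it Duke Math. J.} {\bf 165} (2016), 1965--2004.

\bibitem[GKPT]{GKPT} D. Greb, S. Kebekus, T. Peternell and B. Taji, Harmonic metrics on Higgs sheaves and uniformization of varieties of general type, {\it Math. Ann.} {\bf 378} (2020), 1061--1094.

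\bibitem[HM]{HM} J.-M. Hwang and N. Mok, Uniruled projective manifolds with irreducible reductive $G$-structures, {\it J. Reine Angew. Math.} {\bf 490} (1997), 55--64.

\bibitem[Ist]{Ist} N. Istrati, Twisted holomorphic symplectic forms, {\it Bull. Lond. Math. Soc.} {\bf 48} (2016), 745--756.

\bibitem[KN]{KN} S. Kobayashi and T. Nagano, On filtered Lie algebras and geometric structures I, II, III, {\it J. Math. Mech.} {\bf 13} (1964), 875--907; {\bf 14} (1965), 513--521 and 679--706.

\bibitem[KO1]{KO1} S. Kobayashi and T. Ochiai, Holomorphic structures modeled after compact Hermitian symmetric spaces, in {\it Manifolds and Lie groups}, Progr. Math. {\bf 14}, Birkh\"auser, 1981, 207--222.

\bibitem[KO2]{KO2} S. Kobayashi and T. Ochiai, Holomorphic structures modeled after hyperquadrics, {\it T\^ohoku Math. J.} {\bf 34} (1982), 587--629.

\bibitem[Lan]{Lan} A. Langer, Stability of vector bundles and reduction mod $p$, arXiv:2610.14276.

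\bibitem[LPT]{LPT} F. Loray, J. V. Pereira and F. Touzet, Singular foliations with trivial canonical class, {\it Invent. Math.} {\bf 213} (2018), 1327--1380.

\bibitem[LT]{LT} S. Lu and B. Taji, A characterization of finite quotients of abelian varieties, {\it Int. Math. Res. Not.} (2018), no. 1, 292--319.

\bibitem[Och]{Och} T. Ochiai, Geometry associated with semisimple flat homogeneous spaces, {\it Trans. Amer. Math. Soc.} {\bf 152} (1970), 159--193.

\bibitem[Pat]{Pat} A. Patel, Uniformization of complex projective klt varieties by bounded symmetric domains, preprint, 2023.

\bibitem[Si1]{Si1} C. T. Simpson, Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization, {\it J. Amer. Math. Soc.} {\bf 1} (1988), 867--918.

\bibitem[Si2]{Si2} C. T. Simpson, Subspaces of moduli spaces of rank one local systems, {\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 26} (1993), 361--401.

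\bibitem[Wan]{Wan} B. Wang, Torsion points on the cohomology jump loci of compact K\"ahler manifolds, {\it Math. Res. Lett.} {\bf 23} (2016), 545--563.

\end{thebibliography}

\end{document}
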